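\documentclass[10pt]{amsart}
\usepackage{amssymb,enumitem}
\allowdisplaybreaks[4]
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\GL}{{\rm GL}}
\newcommand{\bZ}{{\mathbf Z}}
\newcommand{\bQ}{{\mathbf Q}}
\newcommand{\bR}{{\mathbf R}}
\newcommand{\bC}{{\mathbf C}}
\newcommand{\bK}{{\mathbf K}}
\newcommand{\bA}{{\mathbf A}}
\newcommand{\bi}{{\mathbf i}}
\newcommand{\be}{{\mathbf e}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\ff}{{\mathfrak f}}
\newcommand{\fd}{{\mathfrak d}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\re}{\operatorname{Re}}

\title[An exact cup product formula]{An exact cup product formula for ${\rm GL}_n\times{\rm GL}_{n-1}$ over number fields}
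\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11F67, Secondary 11F70, 11F75}

\begin{document}

\begin{abstract}
We construct explicit Eichler--Shimura maps for $\GL_n$ over an arbitrary number field, and express the cup product of the resulting classes for $\GL_n\times\GL_{n-1}$ as a critical Rankin--Selberg $L$-value with no undetermined constant. In the presence of a real place, such a formula was known only for $n\le 3$, the case $n=3$ being due to Hara and Namikawa. We deduce uniform integrality of the critical values, with no condition relating the prime to the weights.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The modular symbol method of Kazhdan, Mazur and Schmidt \cite{kms}, developed by Mahnkopf \cite{mah} and Raghuram \cite{rag}, writes a cup product of two cuspidal cohomology classes as a critical value for $\GL_n\times\GL_{n-1}$ times an archimedean integral. Sun \cite{sun} proved that this integral is non-zero. Li, Liu and Sun \cite{lls} determined how it varies with the weights and the critical point; see also \cite{jan,jls}. Their theorem reduces the integral to its value for trivial coefficients. That value is not computed there, but is absorbed into the choice of the cohomology classes.

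To compare an $L$-value with the periods of explicitly given cusp forms, one needs the integral itself. Hara and Namikawa \cite[Theorem 1.1]{hn} evaluated it for $\GL_3\times\GL_2$ over $\bQ$, using the Whittaker functions of \cite{him}. Hara, Miyazaki and Namikawa \cite{hmn} treated all $n$ over totally imaginary fields, using \cite{im}, and Jin and Tian \cite{jt} extended that computation, again at complex places. The formulas of \cite{im} concern principal series, whereas the cohomological representations at a real place are induced from discrete series. In this article we evaluate the integral for every $n$ at both real and complex places.

Let us describe the result. Let $F$ be a number field with $r_1$ real places and discriminant $D_F$, and let $\fd$ be a finite id\`ele generating the different. Let $n\ge2$, and let $\pi^{(n)}$ and $\pi^{(n-1)}$ be cohomological cuspidal automorphic representations of $\GL_n$ and $\GL_{n-1}$ over $F$. Write $\mu=(\mu^\sigma)$ and $\nu=(\nu^\sigma)$ for the highest weights of their coefficient systems, where $\sigma$ runs over the embeddings $F\to\bC$. We fix an integer $j$ such that
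\begin{equation}\label{eq:inter}
\mu^\sigma_i\ \ge\ j-\nu^\sigma_{n-i}\ \ge\ \mu^\sigma_{i+1}\qquad\text{for all $\sigma$ and $1\le i\le n-1$.}
\end{equation}
This is exactly the condition under which the coefficient systems can be paired, so that the cup product exists. If it holds for one $j$, then it holds precisely for those $j$ for which $\frac12+j$ is critical. Put
\begin{equation}\label{eq:e}
e^\sigma_{i,l}=j-\mu^\sigma_i-\nu^\sigma_l+i+l-n,\qquad e(j)=\sum_\sigma\sum_{i+l>n}e^\sigma_{i,l}.
\end{equation}

Let $\varphi$ be a Hecke character of finite order. Choose a non-zero integral ideal $\ff$ which is divisible by the conductors of $\pi^{(n-1)}$ and $\varphi$, and by the conductor of $\pi^{(n)}_v$ for each $v\mid\ff$. In the setting of \cite{hn,hmn}, where $\pi^{(n-1)}$ is unramified and $\varphi=1$, we take $\ff=(1)$. We write $L^{(\ff)}$ for the complete $L$-function with the Euler factors at $\ff$ removed.

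In Section \ref{sec:ES} we construct Eichler--Shimura maps by an explicit recursion from $\GL_{n-2}$ to $\GL_n$. They depend only on the representation and on an admissible signature $\varepsilon$ at the real places. The images of the normalized new vectors are $\Omega^\varepsilon_{\pi^{(n)}}\eta$ and $\Omega^{\varepsilon'}_{\pi^{(n-1)}}\eta'$ with rational classes $\eta$ and $\eta'$, and this defines the periods. Let $I(j,\varphi)$ be the $\varphi$-twisted cup product of $T_\ff\eta$ and $\eta'$, where $T_\ff$ is an explicit averaging operator and $T_{(1)}$ is the identity (Section \ref{sec:per}).

\begin{thm}[=Theorem \ref{thm:main}]\label{thm:intro}
If $\varepsilon_v\varepsilon'_v\varphi_v(-1)=(-1)^{n+j}$ at every real place $v$, then
\[
I(j,\varphi)=2^{r_1}\,c(j,\varphi)\,\sqrt{-1}^{\,-e(j)}\,
\frac{L^{(\ff)}(\frac12+j,\pi^{(n)}\times\pi^{(n-1)}\otimes\varphi)}{\Omega^\varepsilon_{\pi^{(n)}}\,\Omega^{\varepsilon'}_{\pi^{(n-1)}}},
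\]
where, $\chi'$ being the central character of $\pi^{(n-1)}$,
\begin{equation}\label{eq:c}
c(j,\varphi)=\chi'(\fd)^{-1}\varphi(\fd)^{-\binom n2}\,|D_F|^{\,j\binom n2-\binom n3+\frac12\binom{n-1}2}\,({\rm N}\ff)^{\binom{n-1}2}.
\end{equation}
Otherwise $I(j,\varphi)=0$.
\end{thm}

The signatures can always be chosen to satisfy the sign condition. For $F=\bQ$, $\fd=1$ and $\ff=(1)$ we have $c(j,\varphi)=1$. The power of $\sqrt{-1}$ turns the $\Gamma$-factor into the modified Euler factor at infinity of \cite{coa}. The binomial coefficients in the formula of \cite{hn} do not appear, because we pair the coefficient systems by a primitive integral map (Remark \ref{rem:hn}).

The theorem implies that the right-hand side is integral at all primes not dividing ${\rm N}\ff$, apart from a denominator depending only on $F$ and $n$. No prime $p$ with $[F(\zeta_p):F]\ge n$ divides this denominator (Corollary \ref{cor:int}). The uniform integrality theorem of \cite{hmn} assumes that $F$ is totally imaginary and that $p>\max_\sigma(\mu^\sigma_1-\mu^\sigma_n+n-2)$.

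The proof uses explicit Whittaker functions only for $\GL_2$. We induce from $\GL_{n-2}\times\GL_2$ and twist the second block by $|\det|^t$. For large $\re t$ the archimedean integral unfolds. The twist destroys the cocycle condition on $\GL_n$, but the unfolded kernel remains closed, because it is the pull-back of a holomorphic form of top degree (Lemma \ref{lem:coord}). Stokes' theorem then factors the integral into the one for $\GL_{n-1}\times\GL_{n-2}$ and a fibre integral, which is a ratio of Gindikin gamma functions. Finally we continue to $t=0$. This use of Stokes' theorem is modelled on the Thom lemma of Kudla and Millson \cite{km}. Recursions on the rank of a different kind are used in \cite{jac,im,llss}. The results of \cite{sun,lls} are not used.

The article is arranged as follows. Section \ref{sec:not} fixes notation. Section \ref{sec:fin} constructs the integral branching pairing, and Section \ref{sec:rep} collects what we need on cohomological representations. The Eichler--Shimura maps are defined in Section \ref{sec:ES}, and the archimedean integral is evaluated in Section \ref{sec:arch}. Section \ref{sec:glob} contains the global results. Two computations are deferred to Appendices \ref{app:A} and \ref{app:B}.

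\section{Notation}\label{sec:not}

Let $\bK$ be $\bR$ or $\bC$, and let $\Sigma$ be the ordered set of its $d=[\bK:\bR]$ continuous embeddings into $\bC$. We write $|\cdot|$ for the normalized absolute value of $\bK$, and ${\rm sgn}$ for the sign character, which is trivial if $\bK=\bC$. Put $G_n=\GL_n(\bK)$. Let $G_n^0$ be its identity component, $K_n$ the standard maximal compact subgroup and $N_n$ the upper unipotent subgroup. Smaller general linear groups are embedded in the upper left corner unless stated otherwise. We identify $X_n=G_n/K_n$ with the positive hermitian matrices by $g\mapsto gg^*$, and denote the base point by $o$. Set
\[
\bi_n=(-1)^{n-1}\sqrt{-1},\qquad \psi_n(x)=\exp\Bigl(2\pi\bi_n\sum_\sigma\sigma(x)\Bigr),
\]
and $\psi_n(u)=\psi_n(\sum u_{i,i+1})$ for $u\in N_n$. Additive groups and unipotent groups carry products of self-dual measures. An $N_n$-invariant top form on an oriented $X_n$ is integrated over $N_n\backslash X_n$ by means of the quotient measure. We put $\Gamma_\bC(s)=2(2\pi)^{-s}\Gamma(s)$ and
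\[
\Lambda(e)=\sqrt{-1}^{\,-e}\,\Gamma_\bC(e)=2(2\pi\sqrt{-1})^{-e}\Gamma(e)\qquad(e\in\bZ,\ e\ge1).
\]

Let $L$ be a finite dimensional representation of $G_n$. The group acts on $L$-valued differential forms on $X_n$ by $g^{-1}\cdot\omega=g^{-1}\circ g^*\omega$. The \emph{coefficients} of $\omega$ are the components of the vector valued function $g\mapsto(g^{-1}\cdot\omega)_o$. They are $K_n$-finite. Forms with coefficients in a space $V$ of functions make up the $(\mathfrak g_n,K_n)$-complex of $V\otimes L$ \cite[Chapter VII]{bw}.

Globally, $\bA$ is the ad\`ele ring of $F$, and $\psi_n$ also denotes the character of $F\backslash\bA$ with the above archimedean components.

\section{Models of finite dimensional representations}\label{sec:fin}

In this section we treat one embedding at a time and omit $\sigma$. For a family $\mu=(\mu^\sigma)$, all objects are defined by tensor products over $\sigma$.

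\subsection{Highest weight modules}
For a dominant $\mu\in\bZ^n$, consider the functions $f\in\bZ[\GL_n]$ with $f(gb)=\mu(b)f(g)$ for upper triangular $b$, on which $\GL_n$ acts by left translation. Let $L_{\mu,\bZ}$ be the dual of this lattice. Then $L_\mu=L_{\mu,\bZ}\otimes\bC$ is irreducible of highest weight $\mu$. Evaluation at $1$ is a highest weight vector $v_\mu$, and $gv_\mu$ is evaluation at $g$.

For $n\ge2$ we put throughout
\[
k=n-2,\qquad \epsilon=(-1)^n,\qquad \mu^\circ=(\mu_2,\dots,\mu_{n-1}).
\]
We identify $L_{\mu^\circ}$ with the $\diag(1,\GL_k,1)$-submodule of $L_\mu$ generated by $v_\mu=v_{\mu^\circ}$. It is fixed by the unipotent radical of the upper parabolic subgroup of type $(1,k,1)$. For a scalar $z$, a row $\zeta$ and columns $x,y$ of length $k$, set
\[
\gamma(z,\zeta)=\begin{pmatrix}0&1_k&0\\ z&\zeta&1\\ 1&0&0\end{pmatrix},\qquad
u(x,y)=\begin{pmatrix}1_k&x&y\\0&1&0\\0&0&1\end{pmatrix}.
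\]
Define $\gamma_n\in\GL_n(\bZ)$ by $\gamma_0=\emptyset$, $\gamma_1=1$ and $\gamma_n=\gamma(\epsilon,0)\diag(1,\gamma_{n-2},1)$.

\subsection{An integral branching rule}
By the classical branching law, the bilinear forms on $L_\mu\times L_\nu$ which transform under $\GL_{n-1}$ by $\det^j$ span a line if \eqref{eq:inter} holds, and vanish otherwise. Assume \eqref{eq:inter}. Then it also holds for $(\nu,\mu^\circ)$. As in \cite{llss,lls}, we normalize the form at a point of the open orbit. For $n=1$ we put $[v_\mu,1]=1$.

\begin{lem}\label{lem:pair}
There is a unique such form $[\ ,\ ]_{\mu,\nu}$ with $[\gamma_nv_\mu,\gamma_{n-1}v_\nu]_{\mu,\nu}=1$. It maps $L_{\mu,\bZ}\otimes L_{\nu,\bZ}$ onto $\bZ$, and
\begin{equation}\label{eq:rec}
[\gamma(\epsilon,0)v,v']_{\mu,\nu}=[v',v]_{\nu,\mu^\circ}\qquad(v\in L_{\mu^\circ},\ v'\in L_\nu).
\end{equation}
\end{lem}

\begin{proof}
Let $g\in\GL_n$ and $g'\in\GL_{n-1}$. For $1\le i\le n$, let $\Delta_i$ be the determinant formed by the first $i$ columns of $g$ and the first $n-i$ columns of $\diag(g',1)$. For $0\le i\le n-1$, let $\Delta'_i$ be the determinant formed by the first $i$ columns of $g$, with the last row deleted, and the first $n-1-i$ columns of $g'$. With $\lambda_i=j-\nu_{n-i}$, put
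\[
\Phi(g,g')=(\det g)^{\mu_n}(\det g')^{j-\mu_1}\prod_{i=1}^{n-1}\Delta_i^{\mu_i-\lambda_i}(\Delta'_i)^{\lambda_i-\mu_{i+1}}.
\]
By \eqref{eq:inter} this lies in $\bZ[\GL_n\times\GL_{n-1}]$. It has weight $(\mu,\nu)$ under right translation by the upper triangular groups, and $\Phi(hg,hg')=(\det h)^j\Phi(g,g')$. So $\Phi$ is an integral bilinear form of the required kind.

The first column of $\gamma_n$ is ${}^t(0,\dots,0,\epsilon,1)$, and the next $k$ columns are those of $\gamma_{n-2}$ extended by zeros. Hence, for $1\le i\le n-1$,
\[
\Delta_i(\gamma_n,\gamma_{n-1})=\pm\Delta_{n-i}(\gamma_{n-1},\gamma_{n-2}),\qquad
\Delta'_i(\gamma_n,\gamma_{n-1})=\pm\Delta'_{n-1-i}(\gamma_{n-1},\gamma_{n-2}).
\]
By induction $\Phi(\gamma_n,\gamma_{n-1})=\pm1$, and $\pm\Phi$ is the desired form. Since $\gamma(\epsilon,0)\diag(1,h,1)=\diag(h,1,1)\gamma(\epsilon,0)$, both sides of \eqref{eq:rec} transform under $\GL_k$ by $\det^j$. Both equal $1$ at $v=\gamma_{n-2}v_{\mu^\circ}$ and $v'=\gamma_{n-1}v_\nu$, so they coincide.
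\end{proof}

\section{Cohomological representations and their $\Gamma$-factors}\label{sec:rep}

\subsection{The representations $\pi_\mu$}
Let $\mu=(\mu^\sigma)_{\sigma\in\Sigma}$ be dominant and pure, which means that $\mu_i^\sigma+\mu^{\bar\sigma}_{n+1-i}$ is independent of $i$. For $n=1$, let $\pi_\mu$ be the character $\prod_\sigma\sigma(x)^{-\mu^\sigma}$. For $n=2$, put $\ell=\mu_1^\sigma-\mu_2^\sigma$. If $\bK=\bR$, let $\pi_\mu$ be the discrete series of weight $\ell+2$. If $\bK=\bC$, let it be the representation whose restriction to ${\rm SL}_2(\bC)$ is unitarily induced from $(x/\bar x)^{\ell+1}$. In both cases the central character is inverse to that of $L_\mu$. For $n\ge2$ and $t\in\bC$, define
\[
\pi^t_\mu={\rm Ind}_{\bar P}^{G_n}\bigl((\pi_{\mu^\circ}\otimes{\rm sgn})\boxtimes(\pi_{(\mu_1,\mu_n-k)}\otimes|\det|^{t-k/2})\bigr),\qquad\pi_\mu=\pi_\mu^0 .
\]
Here $\bar P$ is the lower parabolic subgroup of type $(k,2)$, and the induction is smooth and normalized.

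The representation $\pi_\mu$ is irreducible and essentially tempered. Put $p_i^\sigma=-\mu_i^\sigma+i-\frac{n+1}2$. The restriction of the Langlands parameter of $\pi_\mu$ to $\bC^\times$ is $\bigoplus_iz^{p_i^\sigma}\bar z^{\,p^{\bar\sigma}_{n+1-i}}$, and $\pi_\mu\cong\pi_\mu\otimes{\rm sgn}$ if $n$ is even. If a cuspidal representation has cohomology with coefficients in $L_\mu$, then $\mu$ is pure and each archimedean component is $\pi_{\mu_v}$ or $\pi_{\mu_v}\otimes{\rm sgn}$ \cite[Lemmes 3.14 and 4.9]{clo}.

\subsection{Critical points and local integrals}
Let $\mu$ and $\nu$ be pure and satisfy \eqref{eq:inter}. That condition says that $e^\sigma_{i,l}\ge1$ for $i+l>n$ and $e^\sigma_{i,l}\le0$ for $i+l\le n$. In the tensor product of the Langlands parameters, each pair $\{(\sigma,i,l),(\bar\sigma,n+1-i,n-l)\}$ contributes one factor $\Gamma_\bC$, attached to the larger exponent. Therefore
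\begin{equation}\label{eq:L}
L(\tfrac12+j+s,\pi^t_\mu\times\pi_\nu)=\prod_\sigma\prod_{i+l>n}\Gamma_\bC(s+\delta_{i,n}t+e^\sigma_{i,l}).
\end{equation}
This is unchanged by a twist by ${\rm sgn}$. At $t=0$ the factor on the other side of the functional equation is $\prod_\sigma\prod_{i+l\le n}\Gamma_\bC(1-s-e^\sigma_{i,l})$. This gives the description of the critical points stated in the introduction.

The following facts are contained in \cite[Chapter 15]{wal} and \cite[Theorems 2.1 and 2.3, Sections 3 and 5]{jac}; for the continuity see also \cite[Section 1]{cps}. We realize $\pi^t_\mu$ in scalar functions by means of the Whittaker models of the inducing representations.

\begin{prop}\label{prop:jac}
\begin{enumerate}[label={\rm(\roman*)}]
\item For a standard section $f_t\in\pi_\mu^t$, the Jacquet integral
\[
W(g)=\int f_t(u(x,y)g)\psi_n(-x_k)\,dx\,dy
\]
converges for large $\re t$ and extends to an entire function of $t$. For each $t$ it defines a non-zero $G_n$-map from $\pi^t_\mu$ onto a space $\cW(\pi_\mu^t)$ of $\psi_n$-Whittaker functions.
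\item For such $W$ and for $W'\in\cW(\pi_\nu)$, the integral
\[
Z(s,W,W')=\int_{N_{n-1}\backslash G^0_{n-1}}W(g)W'(g)|\det g|^{s+j}\,dg
\]
converges absolutely and locally uniformly when $t$ is bounded and $\re s$ is large. The quotient of $Z$ by \eqref{eq:L} is entire in $s$.
\item For fixed $t$, this quotient is bounded by a product of continuous seminorms of $W$ and $W'$, locally uniformly in $s$. For large $\re s$ the same holds for the integral of the absolute value.
\end{enumerate}
\end{prop}

For $\bK=\bR$, our $Z$ is the average of the usual integral and its twist by ${\rm sgn}$. For $n=2$ there is no integration in (i), and the factor $\psi_n(-x_k)$ is omitted.

\section{Eichler--Shimura maps for $\GL_n$}\label{sec:ES}

\subsection{Whittaker forms}
Put $b_n=\lfloor n^2/4\rfloor$ if $\bK=\bR$ and $b_n=\binom n2$ if $\bK=\bC$. Then $b_n=b_{n-2}+dk+1$ and $b_n+b_{n-1}=\dim X_{n-1}$. We define an $L_\mu$-valued $b_n$-form $\omega_\mu$ on $X_n$. For $n\le1$ it is the constant function $v_\mu$.

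Let $n\ge2$. For families $z=(z_\sigma)$ of scalars and $\zeta=(\zeta_\sigma)$ of vectors of length $k$, write
\[
\be(z)=\exp\Bigl(2\pi\bi_n\sum_\sigma z_\sigma\Bigr),\qquad dz=\bigwedge_\sigma dz_\sigma,\qquad d\zeta=\sqrt{-1}^{\,k(d-1)}\bigwedge_\sigma\bigwedge_{l=1}^kd\zeta_{\sigma,l}.
\]
For $\beta\in\bK^k$, the last formula applied to $(\sigma(\beta))$ gives a real volume form $d\beta$, whose measure is the self-dual one. Let $T=\{(\tau_\sigma)\in\bR_{>0}^\Sigma\mid\prod\tau_\sigma=1\}$. This is a point if $\bK=\bR$. If $\bK=\bC$ it is the curve $(\tau,\tau^{-1})$, oriented by $d\tau$. In all integrations along fibres, the fibre differentials are placed first.

Every point of $X_n$ is represented by
\[
\begin{pmatrix}1_k&0\\U&1_2\end{pmatrix}\begin{pmatrix}h&0\\0&h'\end{pmatrix},\qquad U=\begin{pmatrix}U_1\\U_2\end{pmatrix},\quad h'\in\bR_{>0}\begin{pmatrix}y_0&x_0\\0&1\end{pmatrix},\quad y_0>0,
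\]
and $U$, $h'$ and $hh^*\in X_k$ are uniquely determined. On $X_n\times T$ define
\begin{equation}\label{eq:z}
z_\sigma=\sigma(x_0)+\bi_ny_0\tau_\sigma,\qquad\zeta_\sigma=\sigma(U_1)-z_\sigma\,\sigma(U_2).
\end{equation}
Pull $\omega_{\mu^\circ}$ back along $hh^*$, and set
\begin{align}
\omega^{\rm ind}_\mu&=\int_T\be(z)\,dz\wedge d\zeta\wedge\gamma(z,\zeta)\,\omega_{\mu^\circ},\label{eq:ind}\\
\omega^t_\mu&=C_\mu\int\psi_n(-x_k)\;u(x,y)^{-1}\cdot\bigl(|\det h'|^t\,\omega_\mu^{\rm ind}\bigr)\,dx\,dy,\label{eq:om}
\end{align}
where
\begin{equation}\label{eq:C}
C_\mu=\prod_\sigma\Bigl(2\epsilon\prod_{i=2}^{n-1}\Lambda(f_i^\sigma)\Bigr),\qquad f_i^\sigma=\mu_i^\sigma-\mu^\sigma_n+n+1-i.
\end{equation}
Formula \eqref{eq:ind} is an explicit version of the cocycle supplied by Kostant's theorem and Delorme's lemma \cite[III.3.3]{bw}.

\begin{prop}\label{prop:form}
The form $\omega_\mu^t$ is defined for large $\re t$, extends to all $t$, and has coefficients in $\cW(\pi_\mu^t)$. The form $\omega_\mu:=\omega_\mu^0$ is closed and descends to $X_n/\bR_{>0}$.
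\end{prop}

\begin{proof}
We use induction on $n$. The form $\be(z)\gamma(z,\zeta)\,dz\wedge d\zeta$ is the pull-back of a holomorphic form of top degree, so it is closed. It decays exponentially along $T$. Hence $\omega_\mu^{\rm ind}$ is closed. It descends to $X_n/\bR_{>0}$ because $z$, $\zeta$ and $\omega_{\mu^\circ}$ do.

We claim that its coefficients lie in $\pi_\mu$. For $n=2$ this is Lemma \ref{lem:two}. In general, let ${\rm n}(z)=\left(\begin{smallmatrix}1&z\\0&1\end{smallmatrix}\right)$ lie in the complexified lower right block. For $v\in L_{\mu^\circ}$ we have
\[
\gamma(z,\zeta)v=\begin{pmatrix}1_k&0\\U&1_2\end{pmatrix}{\rm n}(z)\gamma(0,0)v,\qquad dz\wedge d\zeta=dz\wedge{\rm n}(z)\cdot dU_1,
\]
where $\GL_2(\bC)^\Sigma$ acts on the constant forms in $U$ by the contragredient action. The vector $dU_1\otimes\gamma(0,0)v$ is a lowest weight vector for this group, of weight $(\mu_n-k,\mu_1)$. It depends $G_k$-equivariantly on $v\in L_{\mu^\circ}\otimes\det$.

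Thus $\omega_\mu^{\rm ind}$ is invariant under the unipotent radical of $\bar P$, and along $U=0$ it is the image of $\omega^{\rm ind}_{(\mu_1,\mu_n-k)}\wedge\omega_{\mu^\circ}$ under a constant linear map which is equivariant for the Levi subgroup up to this twist by $\det$. So each coefficient, evaluated at $\diag(h,h')$, is a finite sum of terms
\[
{\rm sgn}(\det h)|\det h|^{-1}W_1(h)W_2(h'),\qquad W_1\in\cW(\pi_{\mu^\circ}),\quad W_2\in\cW(\pi_{(\mu_1,\mu_n-k)}).
\]
Since $\delta_{\bar P}^{1/2}=|\det h|^{-1}|\det h'|^{k/2}$, the claim follows. Multiplication by $|\det h'|^t$ turns the coefficients into standard sections. The proposition now follows from Proposition \ref{prop:jac} (i), because a $G_n$-map induces a map of relative Lie algebra complexes.
\end{proof}

\subsection{The global maps}
Let $\pi^{(n)}$ be cuspidal and cohomological of weight $\mu$. A character $\varepsilon=(\varepsilon_v)$ of $\pi_0(F_\infty^\times)$ is an \emph{admissible signature} if $\pi^{(n)}_v\cong\pi_{\mu_v}\otimes\varepsilon_v$ for all $v\mid\infty$. There is exactly one if $n$ is odd, and every $\varepsilon$ is admissible if $n$ is even. For an open compact subgroup $\cK$ of $\GL_n(\bA_{\rm fin})$, put
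\[
{\mathcal Y}^{(n)}_\cK=\GL_n(F)\backslash\GL_n(\bA)/K^0_{n,\infty}\cK,\qquad Y^{(n)}_\cK={\mathcal Y}^{(n)}_\cK/\bR_{>0},
\]
and let ${\mathcal L}_\mu$ be the sheaf attached to $L_\mu$. Fix an ordering of the archimedean places. For a $\cK$-invariant $\psi_n$-Whittaker function $W$ of $\pi^{(n)}_{\rm fin}$, define
\[
\delta^\varepsilon(W)=\sum_{\gamma\in N_{n-1}(F)\backslash\GL_{n-1}(F)}\gamma^{-1}\cdot\Bigl(\varepsilon(\det g_\infty)\,W(g_{\rm fin})\bigwedge_{v\mid\infty}\omega_{\mu_v}\Bigr).
\]
By Proposition \ref{prop:form} and the Fourier expansion of cusp forms, this is a closed form on $Y_\cK^{(n)}$ whose coefficients are cusp forms in $\pi^{(n)}$. Its degree is $b=\sum_vb_{n,v}$. It is rapidly decreasing, so it defines a class in $H_{\rm c}^b(Y^{(n)}_\cK,{\mathcal L}_\mu)$ by \cite{bor}. We call $\delta^\varepsilon$ the \emph{Eichler--Shimura map}.

\section{Cup products and archimedean zeta integrals}\label{sec:arch}

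\subsection{The archimedean formula}
Every point of $X_{n-1}$ is represented by a matrix
\[
g=\begin{pmatrix}h&0\\\beta h&a\end{pmatrix},\qquad h\in G_k,\quad\beta\in\bK^k,\quad a>0.
\]
We use $(A,\beta,a)$, with $A=hh^*$, as coordinates. Starting from the point $X_0$, we orient the spaces $X_{n-1}$ by
\begin{equation}\label{eq:or}
{\rm or}_{n-1}=(-1)^{b_{n-1}b_{n-2}}\,da\wedge d\beta\wedge{\rm or}_{n-2}.
\end{equation}
Let $\mu$ and $\nu$ be pure and satisfy \eqref{eq:inter}. Define
\[
\cI^t_{\mu,\nu}(s)=\int_{N_{n-1}\backslash X_{n-1}}|\det g|^s\,[\omega^t_\mu|_{X_{n-1}}\wedge\omega_\nu]_{\mu,\nu},\qquad\cI_{\mu,\nu}=\cI^0_{\mu,\nu}.
\]
This is a finite linear combination of integrals $Z(s,W,W')$, and we continue it meromorphically in $s$. By \eqref{eq:L}, $\cI_{\mu,\nu}(s)$ is holomorphic for $\re s>-1$.

\begin{thm}\label{thm:arch}
For $\bK=\bR$ or $\bC$ and every $n\ge1$, we have
\[
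\cI_{\mu,\nu}(0)=\prod_{\sigma\in\Sigma}\prod_{i+l>n}\Lambda(e^\sigma_{i,l}).
\]
\end{thm}

For $\bK=\bC$, a formula of this kind, with differently normalized classes, is \cite[Theorem 2.17]{hmn}. For $n=1$ both sides equal $1$, so we assume $n\ge2$. We abbreviate $\bi_n$ to $\bi$.

\subsection{A closed kernel}
Let ${\mathcal E}=X_{n-1}\times\bK^k\times T$, with coordinates $(A,\beta,a,y,\tau)$. Let $q\colon{\mathcal E}\to X_{n-1}$ be the projection, with fibres oriented by $dy\wedge d\tau$. The group $G_k$ acts on ${\mathcal E}$ by
\[
h(A,\beta,a,y,\tau)=(hAh^*,\beta h^{-1},a,hy,\tau).
\]
We pull functions on $X_n\times T$ back to ${\mathcal E}$ along $(g,y,\tau)\mapsto(u(0,y)g,\tau)$. Put
\[
\rho=(1+y^*A^{-1}y)^{1/2},\qquad r_\sigma=a\tau_\sigma/\rho .
\]

\begin{lem}\label{lem:coord}
The $X_k$-component of $u(0,y)g$ is $A+yy^*$, and on ${\mathcal E}$ we have
\begin{gather}
z_\sigma=-\sigma(\beta y)+\bi a\rho\tau_\sigma,\qquad\zeta_\sigma=\sigma(\beta)-\bi r_\sigma\,\sigma(y^*A^{-1}),\label{eq:zz}\\
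|\det h'|=\prod_\sigma r_\sigma,\qquad z_\sigma+\zeta_\sigma\,\sigma(y)=\bi r_\sigma.\label{eq:key}
\end{gather}
For every $t\in\bC$, the $(L_{\mu^\circ}\otimes L_\nu)^*$-valued form
\[
\Theta_t=\be(z)\,|\det h'|^t\,\bigl[u(0,y)^{-1}\gamma(z,\zeta)\,(\cdot),\,(\cdot)\bigr]_{\mu,\nu}\;dy\wedge dz\wedge d\zeta
\]
on ${\mathcal E}$ is closed. It satisfies $(h^*\Theta_t)(hv\otimes hv')=|\det h|^j\Theta_t(v\otimes v')$ for $h\in G_k^0$.
\end{lem}

\begin{proof}
We have
\[
u(0,y)g=\begin{pmatrix}1_k&0&0\\\beta&1&0\\0&0&1\end{pmatrix}\begin{pmatrix}1_k&0&0\\0&1&-\beta y\\0&0&1\end{pmatrix}\begin{pmatrix}h&0&y\\0&a&0\\0&0&1\end{pmatrix}.
\]
The Gram matrix of the last factor shows that its $X_k$-component is $A+yy^*$, and that its other coordinates are
\[
U_1=0,\qquad U_2=y^*(A+yy^*)^{-1}=\rho^{-2}y^*A^{-1},\qquad h'=\diag(a,\rho^{-1}).
\]
The middle factor adds $-\sigma(\beta y)$ to $z_\sigma$ and fixes $\zeta_\sigma$. The first factor adds $\sigma(\beta)$ to $\zeta_\sigma$ and fixes $z_\sigma$. This proves \eqref{eq:zz} and the first half of \eqref{eq:key}. The second half follows from $a\rho\tau_\sigma-r_\sigma(\rho^2-1)=r_\sigma$.

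By \eqref{eq:key}, $|\det h'|^t=\prod_\sigma\bigl((z_\sigma+\zeta_\sigma\sigma(y))/\bi\bigr)^t$ is a holomorphic function of the variables $z_\sigma,\zeta_\sigma,\sigma(y)$. Hence $\Theta_t$ is the pull-back of a holomorphic form of top degree on an open subset of $(\bC^{2k+1})^\Sigma$, and is closed. Finally, $h$ fixes $z$ and $r_\sigma$ and sends $\zeta$ to $\zeta h^{-1}$. The equivariance then follows from
\begin{equation}\label{eq:ug}
u(0,y)^{-1}\gamma(z,\zeta)=\begin{pmatrix}-y&1_k&0\\z&\zeta&1\\1&0&0\end{pmatrix}.
\end{equation}
\end{proof}

Consider the closed form $\Psi=\omega_{\mu^\circ}\wedge\omega_\nu$ on $X_k\times X_{n-1}$. It is $N_k$-invariant, since $\psi_{n-2}\psi_{n-1}=1$. For $0\le\vartheta\le1$, define $G_k$-equivariant maps $H_\vartheta\colon{\mathcal E}\to X_k\times X_{n-1}$ by
\[
H_\vartheta(A,\beta,a,y,\tau)=\bigl(A+\vartheta yy^*,\ (A,\ \vartheta\beta,\ 1-\vartheta+\vartheta a)\bigr).
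\]
Integrating the pull-back of $\Psi$ over $\vartheta$ gives a form $\Xi$ on ${\mathcal E}$ with $d\Xi=H_1^*\Psi-H_0^*\Psi$. For large $\re t$ we shall use the $N_k$-invariant scalar forms
\[
\alpha_1=q_*(\Theta_t\wedge H_1^*\Psi),\qquad\alpha_0=q_*(\Theta_t\wedge H_0^*\Psi),\qquad\xi=q_*(\Theta_t\wedge\Xi)
\]
on $X_{n-1}$. By \eqref{eq:ind}, \eqref{eq:om} and the Whittaker property of $\omega_\nu$,
\begin{equation}\label{eq:unf}
[\omega_\mu^t|_{X_{n-1}}\wedge\omega_\nu]_{\mu,\nu}=C_\mu\int_{\bK^k}u(x,0)^*\alpha_1\,dx .
\end{equation}

\subsection{Convergence}
Fix $s_1>0$ such that the integrals $Z$ for the pair $(\pi_\nu,\pi_{\mu^\circ})$ converge absolutely for $\re s\ge s_1$, with the bounds of Proposition \ref{prop:jac} (iii). Put
\[
D=\{s\mid-\tfrac12<\re s<s_1+1,\ -1<\operatorname{Im}s<1\},\qquad D^+=\{s\in D\mid\re s>s_1\}.
\]
Give $X_{n-1}$ a $G_{n-1}$-invariant Riemannian metric. Let ${\mathcal F}\subset{\mathcal E}$ be the locus $A=1_k$, oriented by $dy\wedge d\tau\wedge da\wedge d\beta$.

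\begin{lem}\label{lem:conv}
Suppose that $\re t$ is sufficiently large.
\begin{enumerate}[label={\rm(\roman*)}]
\item The forms $\alpha_0,\alpha_1,\xi$ are of class $C^1$, and $d\xi=\pm(\alpha_1-\alpha_0)$.
\item For $s\in D^+$, their norms multiplied by $|\det g|^{\re s}$ are integrable on $N_k\backslash X_{n-1}$.
\item The integral of $|\det g|^s\,d\log|\det g|\wedge\xi$ over $N_k\backslash X_{n-1}$ extends holomorphically from $D^+$ to $D$.
\item The integral ${\mathcal G}(s,t)=\int_{\mathcal F}|a|^s\Theta_t$ converges absolutely once the $y$-integration has been performed, and is holomorphic for $s\in D$.
\end{enumerate}
\end{lem}

\begin{proof}
On ${\mathcal F}$, Lemma \ref{lem:coord} gives
\[
\be(z)|\det h'|^t=\psi_n(-\beta y)E_t,\qquad E_t=\exp\Bigl(-2\pi a\rho\sum_\sigma\tau_\sigma\Bigr)(a/\rho)^{dt}.
\]
Put $R=\rho+a+a^{-1}+\sum\tau_\sigma$. Since $\rho\ge1$, we have the following fact.
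\begin{equation}\label{eq:dom}
\text{For each $C$, the function $R^CE_t$ is integrable in $(a,y,\tau)$ if $\re t$ is large.}
\end{equation}
Call a function of $(\beta,a,y,\tau,\vartheta)$ \emph{tame} if it is a polynomial in the real coordinates of $\beta$, with coefficients that are smooth semialgebraic functions of the other variables. Such coefficients, and all their derivatives, are bounded by powers of $R$.

The map $H_\vartheta$ sends a point of ${\mathcal F}$ to $(g_2o,g_1o)$, where
\[
g_1=\begin{pmatrix}1_k&0\\\vartheta\beta&1-\vartheta+\vartheta a\end{pmatrix},\qquad g_2=(1_k+\vartheta yy^*)^{1/2}.
\]
The entries of $g_1^{\pm1}$ and $g_2^{\pm1}$ are tame. Parametrize $X_{n-1}$ by $h\left(\begin{smallmatrix}1&0\\\beta&a\end{smallmatrix}\right)o$ with $h\in G_k^0$, and use the frame obtained by translating an orthonormal frame at $o$. By equivariance, each component of $\xi$, multiplied by the density of the Riemannian measure, is a finite sum of integrals over $\tau$ and $\vartheta$ of functions
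\begin{equation}\label{eq:shape}
|\det h|^j\int_{\bK^k}\psi_n(-\beta y)\,E_t\;c\;W'(hg_1)\,W''(hg_2)\,dy .
\end{equation}
Here $c$ is tame, $W'\in\cW(\pi_\nu)$ and $W''\in\cW(\pi_{\mu^\circ})$. The same holds for $d\log|\det g|\wedge\xi$, and for $\alpha_0$ and $\alpha_1$ with $\vartheta$ fixed.

Whittaker functions have moderate growth. So the integrands and their first derivatives are $O(R^CE_{\re t})$ for a fixed $C$, locally uniformly on $X_{n-1}$. Hence $q_*$ commutes with $d$ up to sign. As $\Theta_t$ is closed, this proves (i).

To gain decay in $\beta$, integrate by parts in \eqref{eq:shape} with $(1-\Delta_y)^M$, where $\Delta_y$ is the Laplacian. A derivative in $y$ multiplies $E_t$ by a tame function independent of $\beta$. It replaces $W''(hg_2)$ by a sum of Lie derivatives of $W''$ at $hg_2$, with coefficients of the same kind. It affects neither $W'(hg_1)$ nor the bound on the degree of $c$ in $\beta$. Thus \eqref{eq:shape} is $(1+4\pi^2d^2\|\beta\|^2)^{-M}$ times a finite sum of expressions of the same shape, with the same $W'$ and the same bound on the degree in $\beta$.

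Now multiply by $|\det g|^s=|\det h|^s|a|^s$ and integrate over $h\in N_k\backslash G_k^0$. This produces $Z(s,g_1W',g_2W'')$, which is holomorphic for $\re s>-1$ by \eqref{eq:L}. By Proposition \ref{prop:jac} (iii) and the moderate growth of the two representations, it is $O(\|g_1\|^{C_0}\|g_2\|^{C_0})$ on $D$, with $C_0$ independent of $W'$ and $W''$. Here $\|g\|$ bounds the entries of $g^{\pm1}$. On $D^+$ the integral of the absolute value obeys the same bound. The remaining integrand is therefore
\[
O\bigl((1+\|\beta\|)^{C_1-2M}R^{C_M}E_{\re t}\bigr),
\]
uniformly in $\vartheta$ and $s$, where $C_1$ does not depend on $M$. Choose first $M$ and then $\re t$ large, and apply \eqref{eq:dom}. This proves (ii) and (iii). The same argument without the Whittaker functions proves (iv).
\end{proof}

\subsection{Reduction of the rank}

\begin{prop}\label{prop:rec}
Put $\kappa=(2\pi\sqrt{-1})^{-1}$. For large $\re t$ we have
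\begin{equation}\label{eq:recI}
\cI^t_{\mu,\nu}(0)=C_\mu\,G(t)\,\cI_{\nu,\mu^\circ}(0),\qquad
G(t)=\prod_\sigma\epsilon\,(2\pi)^{-t}\,\frac{\prod_{l=1}^{n-1}\kappa^{e^\sigma_{n,l}}\,\Gamma(t+e^\sigma_{n,l})}{\prod_{i=2}^{n-1}\kappa^{f^\sigma_i}\,\Gamma(t+f^\sigma_i)}.
\end{equation}
\end{prop}

\begin{proof}
Let $s\in D^+$. The elements $u(x,0)$ represent $N_k\backslash N_{n-1}$. By \eqref{eq:unf}, Lemma \ref{lem:conv} (ii) and Fubini's theorem, the integral defining $\cI^t_{\mu,\nu}(s)$ converges absolutely, and
\[
\cI^t_{\mu,\nu}(s)=C_\mu\int_{N_k\backslash X_{n-1}}|\det g|^s\alpha_1 .
\]
The defining integral is a Mellin transform which also converges for large $\re s$. So it converges for all $\re s>s_1$, and agrees there with its meromorphic continuation.

Let $\Gamma$ be a cocompact lattice in $N_k$. On a complete oriented Riemannian manifold, $\int d\alpha=0$ whenever $\alpha$ and $d\alpha$ are integrable \cite{gaf}. Apply this to $|\det g|^s\xi$ on $\Gamma\backslash X_{n-1}$. We obtain
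\[
\int_{N_k\backslash X_{n-1}}|\det g|^s(\alpha_1-\alpha_0)=\pm s\int_{N_k\backslash X_{n-1}}|\det g|^s\,d\log|\det g|\wedge\xi .
\]
By Lemma \ref{lem:conv} (iii), the right-hand side extends holomorphically to $D$ and vanishes at $s=0$.

It remains to integrate $\alpha_0$. The form $H_0^*\Psi$ is the pull-back, under $A\colon{\mathcal E}\to X_k$, of the top form $\omega_{\mu^\circ}\wedge\omega_\nu|_{X_k}$. So only the restriction of $\Theta_t$ to the fibres of $A$ contributes. Fix a positive invariant volume form ${\rm vol}$ on $X_k$, with corresponding Haar measure $dh$. Define ${\bf w}(h)\in L_\nu\otimes L_{\mu^\circ}$ and ${\bf Z}(s)$ by
\[
\bigl(h^{-1}\cdot(\omega_\nu|_{X_k}\wedge\omega_{\mu^\circ})\bigr)_o={\bf w}(h)\,{\rm vol}_o,\qquad{\bf Z}(s)=\int_{N_k\backslash G^0_k}{\bf w}(h)|\det h|^{s+j}dh .
\]
Then ${\bf Z}(s)$ is holomorphic on $D$, and $[{\bf Z}(s)]_{\nu,\mu^\circ}=\cI_{\nu,\mu^\circ}(s)$. The sign in \eqref{eq:or} compensates for interchanging the two forms. Hence the equivariance of $\Theta_t$ gives
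\[
\int_{N_k\backslash X_{n-1}}|\det g|^s\alpha_0=\langle{\mathcal G}(s,t),{\bf Z}(s)\rangle .
\]
By Proposition \ref{prop:fibre}, ${\mathcal G}(0,t)=G(t)[\ ,\ ]_{\nu,\mu^\circ}$. Continuing to $s=0$ gives \eqref{eq:recI}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:arch}]
The quotient of $\cI^t_{\mu,\nu}(s)$ by \eqref{eq:L} is entire in $s$ for each $t$. It is jointly holomorphic when $t$ is bounded and $\re s$ is large. By Hartogs' lemma \cite[Lemma 2.2.11]{hor} it is holomorphic on $\bC^2$. Hence both sides of \eqref{eq:recI} are holomorphic for $\re t>-1$, and we may put $t=0$. By \eqref{eq:C},
\[
\cI_{\mu,\nu}(0)=\prod_\sigma\prod_{l=1}^{n-1}\Lambda(e^\sigma_{n,l})\cdot\cI_{\nu,\mu^\circ}(0).
\]
The integers \eqref{eq:e} for the pair $(\nu,\mu^\circ)$ are the $e^\sigma_{i,l}$ with $2\le i\le n-1$, and those which occur in the theorem for that pair are the ones with $i+l>n$. The result follows by induction.
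\end{proof}

\section{Evaluation of period integrals}\label{sec:glob}

\subsection{Periods and cup products}\label{sec:per}
We return to the setting of the introduction. At a finite place $v$, the character $\psi^\circ(x)=\psi_{n,v}(\fd_v^{-1}x)$ has conductor $\cO_v$. Let $W_v^\circ$ be the $\psi^\circ$-Whittaker new vector of $\pi^{(n)}_v$ with $W^\circ_v(1)=1$. Put
\[
W^{(n)}(g)=\prod_{v\nmid\infty}W_v^\circ(\fd^{(n)}_vg_v),\qquad\fd^{(n)}=\diag(\fd^{n-1},\dots,\fd,1).
\]
This is a $\psi_n$-Whittaker function. Let $E\subset\bC$ be a number field containing the conjugates of $F$ and the fields of rationality of both representations. At the level of the new vector, the part of $H_{\rm c}^b$ belonging to $\pi^{(n)}_{\rm fin}$ and $\varepsilon$ is a line defined over $E$ \cite{clo,rs}. Choose an $E$-rational generator $\eta$ of it, and likewise $\eta'$ for $(\pi^{(n-1)},\varepsilon')$. Following \cite{rs,hn}, define the periods by
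\[
\delta^\varepsilon(W^{(n)})=\Omega^\varepsilon_{\pi^{(n)}}\eta,\qquad\delta^{\varepsilon'}(W^{(n-1)})=\Omega^{\varepsilon'}_{\pi^{(n-1)}}\eta' .
\]
They are non-zero, because a non-zero cuspidal cocycle is harmonic and has a non-zero class \cite[II.3.1]{bw}, \cite{bor}. They do not depend on $j$, $\varphi$ or $\ff$.

At the places dividing $\ff$ we use Howe vectors; see \cite{bar}. Let $v\mid\ff$, let $\varpi$ be a uniformizer, and put $c={\rm ord}_v\ff$. Set
\[
J_v=t_v\bigl(1+\varpi^c{\rm M}_n(\cO_v)\bigr)t_v^{-1},\qquad t_v=\diag(1,\varpi^{2c},\dots,\varpi^{2c(n-1)}).
\]
Then $\psi_J(g)=\psi^\circ(\sum g_{i,i+1})$ is a character of $J_v$. Let $T_v$ be the average of $\psi_J(g)^{-1}g$ over $J_v$, and let $T_\ff=\prod_{v\mid\ff}T_v$. Put $\cK'_v=J_v\cap(1+\varpi^c{\rm M}_{n-1}(\cO_v))$ for $v\mid\ff$, and $\cK'_v=\GL_{n-1}(\cO_v)$ at the other finite places. Let $\cK'=\prod\cK'_v$.

\begin{lem}\label{lem:howe}
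For $v\mid\ff$, the restriction of $W=T_vW_v^\circ$ to $\GL_{n-1}(F_v)$ is supported on $N_{n-1}(F_v)\cK'_v$ and equals $1$ on $\cK'_v$.
\end{lem}

\begin{proof}
The group $J_v$ is the product of its upper unipotent part and its lower triangular part. The latter fixes $W_v^\circ$ and lies in $\ker\psi_J$. So $W(1)=1$, and $W=\psi_J=1$ on $\cK_v'$.

Suppose that $g\in\GL_m(F_v)$, $m<n$ and $W(g)\neq0$. Translate on the right by the unipotent elements of $J_v$ whose off-diagonal entries form a column $x$ in position $m+1$. This gives $\psi^\circ((gx)_m)=\psi^\circ(x_m)$ whenever $x_l\in\varpi^{c(2l-2m-1)}\cO_v$ for all $l$. Hence $g_{m,l}\in\delta_{m,l}+\varpi^{c(1+2m-2l)}\cO_v$. So $g$ has the same last row as an element of $J_v\cap\GL_m$, that is, $g\in N_m\GL_{m-1}(J_v\cap\GL_m)$. By induction on $m$, $g\in N_m(J_v\cap\GL_m)$. For $m=n-1$ this set is $N_{n-1}\cK'_v$.
\end{proof}

The inclusion of groups induces a proper map $\iota\colon{\mathcal Y}^{(n-1)}_{\cK'}\to Y^{(n)}_\cK$, where $\cK\supset\cK'$ fixes $T_\ff\eta$. We give $\GL_{n-1}(F_\infty)/K^0_{n-1,\infty}$ a $\GL_{n-1}(F_\infty)$-invariant orientation. On the identity component it is the product of the orientations \eqref{eq:or}, multiplied by the sign which reorders $\bigwedge_v\omega_{\mu_v}\wedge\bigwedge_v\omega_{\nu_v}$ into $\bigwedge_v(\omega_{\mu_v}\wedge\omega_{\nu_v})$. The function
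\[
{\rm Tw}_j(g)=|\det g|_\bA^j\prod_\sigma\sigma(\det g_\infty)^{-j}
\]
is locally constant with rational values, and it trivializes the sheaf attached to $\det^j$. Define
\[
I(j,\varphi)=\int_{{\mathcal Y}^{(n-1)}_{\cK'}}\varphi(\det g)\,{\rm Tw}_j(g)\,[\iota^*T_\ff\eta\cup\eta']_{\mu,\nu}.
\]
This is an orbifold integral: it is $[\cK':\cK'']^{-1}$ times the integral at any torsion-free level $\cK''\subset\cK'$.

\subsection{Main result}

\begin{thm}\label{thm:main}
Assume \eqref{eq:inter}, and let $\varepsilon$ and $\varepsilon'$ be admissible. With $e(j)$ and $c(j,\varphi)$ as in \eqref{eq:e} and \eqref{eq:c}, we have
\[
I(j,\varphi)=\prod_{v\ {\rm real}}\bigl(1+(-1)^{n+j}\varepsilon_v\varepsilon'_v\varphi_v(-1)\bigr)\cdot\frac{c(j,\varphi)}{\sqrt{-1}^{\,e(j)}}\cdot
\frac{L^{(\ff)}(\frac12+j,\pi^{(n)}\times\pi^{(n-1)}\otimes\varphi)}{\Omega^\varepsilon_{\pi^{(n)}}\,\Omega^{\varepsilon'}_{\pi^{(n-1)}}}.
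\]
\end{thm}

\begin{proof}
Multiply $I(j,\varphi)$ by the two periods. The classes are then represented by the forms $\delta^\varepsilon(T_\ff W^{(n)})$ and $\delta^{\varepsilon'}(W^{(n-1)})$. Insert $|\det g|_\bA^s$ into the integral. The result is a finite sum of global Rankin--Selberg integrals, for the Haar measure with ${\rm vol}(\cK')=1$. It is entire in $s$, and for large $\re s$ it unfolds into a product of local Whittaker integrals (see \cite{kms,rag}). We compute the local factors and continue to $s=0$.

A complex place contributes $\cI_{\mu_v,\nu_v}(s)$. At a real place, $G_{n-1}/K_{n-1}^0$ consists of two copies of $X_{n-1}$. A diagonal reflection changes the sign of $n-2$ independent entries of a symmetric matrix. So the invariant orientation on the second copy is $(-1)^n{\rm or}_{n-1}$. The integrand there has the additional factor $(-1)^j\varepsilon_v\varepsilon'_v\varphi_v(-1)$. The place therefore contributes
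\[
\bigl(1+(-1)^{n+j}\varepsilon_v\varepsilon'_v\varphi_v(-1)\bigr)\,\cI_{\mu_v,\nu_v}(s).
\]
By Theorem \ref{thm:arch} and \eqref{eq:L}, $\prod_{v\mid\infty}\cI_{\mu_v,\nu_v}(0)$ is $\sqrt{-1}^{\,-e(j)}$ times the archimedean $L$-factor at $\frac12+j$.

At a finite place we have $\fd^{(n)}=\diag(\fd\,\fd^{(n-1)},1)$, and we take $\fd_v\fd_v^{(n-1)}g$ as the new variable. This produces the factor
\[
\chi'_v(\fd_v)^{-1}\,\bigl(\varphi_v(\fd_v)|\fd_v|^{s+j}\bigr)^{-\binom n2}\,|\fd_v|^{\binom n3},
\]
in which the last term is the modulus character of the Borel subgroup at $\fd_v^{(n-1)}$. Replacing the self-dual measure on $N_{n-1}(F_v)$ by the one giving volume $1$ to $N_{n-1}(\cO_v)$ produces a further factor $|\fd_v|^{-\frac12\binom{n-1}2}$. For $v\nmid\ff$, the remaining integral is the local $L$-factor at $\frac12+j+s$, by the defining property of the new vector \cite{jpss,mat}. For $v\mid\ff$, Lemma \ref{lem:howe} shows that it equals ${\rm vol}(N_{n-1}(F_v)\cap\cK'_v)^{-1}=|\varpi|^{-c\binom{n-1}2}$. Since $\prod_v|\fd_v|=|D_F|^{-1}$, the product of all these constants at $s=0$ is $c(j,\varphi)$.
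\end{proof}

\begin{rem}\label{rem:hn}
The case treated in \cite{hn} is $F=\bQ$, $n=3$, $\ff=(1)$, with
\[
\mu=(2w,w,0),\qquad w=\tfrac{l_3}2-1,\qquad\nu=(l_2-1,0),\qquad j=m-2
\]
in the notation used there. The integers $e_{3,2},e_{3,1},e_{2,2}$ are $m$, $m-l_2$, $m-\frac{l_3}2$. Hence $\sqrt{-1}^{\,-e(j)}=\sqrt{-1}^{\,l_3/2+l_2-3m}$, which is the power occurring in the modified Euler factor of \cite[Remark 7.3]{hn}. The branching operator $\nabla_{p,q}$ of \cite{hn} sends an extremal vector $(aX+bY+cZ)^w(a'A+b'B+c'C)^w$ to
\[
\binom wp\binom wq\,c^p\,c'^q\,(aX+bY)^{w-p}(b'X-a'Y)^{w-q}.
\]
Comparing with $\Phi$, we see that the pairing used there is $\pm\binom wp\binom wq$ times the primitive pairing of Lemma \ref{lem:pair}. These are the two binomial coefficients of \cite[Theorem 1.1]{hn}. The normalization of the classes and the labelling of the signatures in \cite{hn} differ from ours.
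\end{rem}

\subsection{Integrality}
Let $\mathfrak p$ be a prime of $E$ above $p$, and let $\cO$ be the localization of the ring of integers of $E$ at $\mathfrak p$. The lattices $L_{\mu,E}\cap g_p(L_{\mu,\bZ}\otimes\cO_{E_{\mathfrak p}})$ define a sheaf ${\mathcal L}_{\mu,\cO}$. We call a period \emph{$\mathfrak p$-optimal} if $\eta$ generates the intersection of $E\eta$ with the image of $H^b_{\rm c}(Y^{(n)}_\cK,{\mathcal L}_{\mu,\cO})$, where $\cK$ is the level of the new vector; compare \cite{hmn}. Let $w_{F,n}$ be the greatest common divisor of the orders of $\GL_{n-1}(\cO_F/\mathfrak q)$, taken over the primes $\mathfrak q\nmid2D_F$.

\begin{cor}\label{cor:int}
Let the periods be $\mathfrak p$-optimal and let $p\nmid{\rm N}\ff$. For every $j$ satisfying \eqref{eq:inter}, and all $\varphi,\varepsilon,\varepsilon'$ satisfying the sign condition of Theorem \ref{thm:intro}, the number
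\[
w_{F,n}\,2^{r_1}\,c(j,\varphi)\,\frac{L^{(\ff)}(\frac12+j,\pi^{(n)}\times\pi^{(n-1)}\otimes\varphi)}{\Omega^\varepsilon_{\pi^{(n)}}\,\Omega^{\varepsilon'}_{\pi^{(n-1)}}}
\]
is integral over $\cO$. If $[F(\zeta_p):F]\ge n$, in particular if $p>n$ and $p\nmid D_F$, then $p\nmid w_{F,n}$.
\end{cor}

\begin{proof}
Let $\bar\cO$ be the integral closure of $\cO$ in $\bC$. Each $J_v$ has pro-order prime to $p$, and $v\nmid p$. So $T_\ff$ is an $\bar\cO$-linear combination of Hecke operators away from $p$, and $T_\ff\eta$ is an integral class. The number ${\rm Tw}_j(g)\,{\rm N}_{F/\bQ}(\det g_p)^j$ is a $p$-adic unit. By Lemma \ref{lem:pair}, ${\rm Tw}_j[\ ,\ ]_{\mu,\nu}$ therefore pairs the two integral sheaves into the constant sheaf $\cO$.

For $\mathfrak q\nmid2D_F$, let $\cK''$ be the kernel of reduction modulo $\mathfrak q$ on $\cK'$. This level is torsion-free, so ${\mathcal Y}^{(n-1)}_{\cK''}$ is an oriented manifold. Hence $[\cK':\cK'']\,I(j,\varphi)\in\bar\cO$. The index divides the order of $\GL_{n-1}(\cO_F/\mathfrak q)$. Varying $\mathfrak q$ gives $w_{F,n}I(j,\varphi)\in\bar\cO$, and Theorem \ref{thm:main} gives the first assertion.

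By the Chebotarev density theorem there is a prime $\mathfrak q\nmid2pD_F$ whose norm has order $[F(\zeta_p):F]$ modulo $p$. If this order is at least $n$, then $p$ does not divide the order of $\GL_{n-1}(\cO_F/\mathfrak q)$.
\end{proof}

\appendix

\section{The Whittaker form for $\GL_2$}\label{app:A}

The following statement is classical. We verify it for the particular integral \eqref{eq:ind}.

\begin{lem}\label{lem:two}
For $n=2$, the coefficients of $\omega_\mu^{\rm ind}$ lie in the $\psi_2$-Whittaker model of $\pi_\mu$.
\end{lem}

\begin{proof}
Put $\bi=\bi_2$ and ${\bf W}(g)=(g^{-1}\cdot\omega_\mu^{\rm ind})_o$. This function has the central character of $\pi_\mu$, and
\[
{\bf W}(ugg_0)=\psi_2(u)\,g_0^{-1}{\bf W}(g)\qquad(u\in N_2,\ g_0\in K_2).
\]
As a representation of ${\rm SL}_2$, each factor of $L_\mu$ is ${\rm Sym}^\ell\bC^2$, and $\gamma(z)v_\mu$ is a constant multiple of $\bigotimes_\sigma{}^t(z_\sigma,1)^\ell$.

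Let $\bK=\bR$ and $g=\left(\begin{smallmatrix}*&*\\c_1&c_2\end{smallmatrix}\right)\in{\rm SL}_2(\bR)$. Then ${\bf W}(g)$ is a fixed vector times $\be(g\bi)(c_1\bi+c_2)^{-\ell-2}$. This is the Whittaker function of extremal weight in the discrete series of weight $\ell+2$, and it extends by zero to $\det g<0$. Every coefficient is a linear combination of this function and its right translate by $\diag(-1,1)$.

Let $\bK=\bC$ and $g=\diag(a^{1/2},a^{-1/2})$ with $a>0$. Above $o$ we have $(z_\sigma)=(u,-u^{-1})$ with $u=\bi\tau$. There, the part of $dz$ containing $d\tau$ is
\[
\frac{d\tau}\tau\wedge(u\,d\bar x_0-2\,dy_0-u^{-1}dx_0)=-u^{-1}\frac{d\tau}{\tau}\wedge\det(Y{\bf v},{\bf v}),
\]
where ${\bf v}={}^t(u,1)$ and $Y=\left(\begin{smallmatrix}dy_0&dx_0\\d\bar x_0&-dy_0\end{smallmatrix}\right)$. Put $w_0=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$, so that $\bar g_0w_0=w_0g_0$ for $g_0\in{\rm SU}(2)$. The rule
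\[
{\bf v}^{2\ell+2}\longmapsto\det(Y{\bf v},{\bf v})\otimes{\bf v}^\ell\otimes(w_0{\bf v})^\ell
\]
defines an ${\rm SU}(2)$-equivariant linear map $S$ on ${\rm Sym}^{2\ell+2}\bC^2$. Up to a constant, ${\bf W}(g)$ is the image under $S$ of
\begin{equation}\label{eq:bessel}
a^{\ell+2}\int_0^\infty e^{-2\pi a(\tau+\tau^{-1})}\,\tau^{-\ell-1}\;{}^t(\bi\tau,1)^{2\ell+2}\,\frac{d\tau}\tau .
\end{equation}

On the other hand, put $\phi({\bf v})={\bf v}^{2\ell+2}e^{-2\pi{\bf v}^*{\bf v}}$. By the construction of Whittaker models in \cite[Section 6]{jl}, the components of
\[
{\bf W}'(g)=\int_{\bC^\times}\Bigl(\int_\bC\phi\bigl(c\,g^{-1}\,{}^t(x,1)\bigr)\psi_2(x)\,dx\Bigr)(\bar c/c)^{\ell+1}\,c\bar c\;d^\times c\qquad(g\in{\rm SL}_2(\bC))
\]
are Whittaker functions of $\pi_\mu$. For a holomorphic polynomial $P$ we have
\[
\int_\bC P(x)e^{-2\pi x\bar x}\psi_2(bx)\,dx=P(\bi\bar b)\,e^{-2\pi b\bar b}.
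\]
Apply this with $b=a^{1/2}/c$ after rescaling $x$, and put $\tau=(c\bar c)^{-1}$. We find that ${\bf W}'(\diag(a^{1/2},a^{-1/2}))$ is a non-zero constant times \eqref{eq:bessel}. The functions ${\bf W}$ and $S\circ{\bf W}'$ transform in the same way under $N_2$ and ${\rm SU}(2)$. They are therefore proportional.
\end{proof}

\section{The fibre integral}\label{app:B}

Let ${\bf E}$ be the linear form on polynomials in a row $\zeta$ and a column $y'$, both of length $k$, given in multi-index notation by ${\bf E}(\zeta^Iy'^J)=\delta_{I,J}\,I!$. For $\varrho>0$ put
\[
M_\varrho=\begin{pmatrix}1_k&y'\\\zeta&\varrho+\zeta y'\end{pmatrix}.
\]
Since $\det M_\varrho=\varrho$, this matrix acts on any algebraic representation by polynomials in $\zeta$ and $y'$.

\begin{lem}\label{lem:gind}
Let $v$ be a vector of the $\GL_{k+1}$-module $L_\lambda$ which lies in the $\GL_k$-constituent of highest weight $\lambda'$. For large $\re\alpha$,
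\[
\int_0^\infty e^{-\varrho}\varrho^\alpha\,{\bf E}(M_\varrho v)\,d\varrho=\frac{\prod_{i=1}^{k+1}\Gamma(\alpha+\lambda_i+k+2-i)}{\prod_{i=1}^{k}\Gamma(\alpha+\lambda'_i+k+2-i)}\;v .
\]
\end{lem}

\begin{proof}
Let $H$ run over the positive complex hermitian matrices of size $m$, with Lebesgue measure $dH$. On the $\GL_m$-module $L_\lambda$ we have
\begin{equation}\label{eq:gind}
\int e^{-{\rm tr}H}(\det H)^\alpha\,Hv\,dH=\pi^{m(m-1)/2}\prod_{i=1}^m\Gamma(\alpha+\lambda_i+m+1-i)\cdot v .
\end{equation}
Indeed, the operator commutes with ${\rm U}(m)$ and so is a scalar. The matrix coefficient of a highest weight vector is a product of powers of the leading principal minors of $H$. Its integral is Gindikin's gamma function \cite[Theorem VII.1.1]{fk}.

Take $m=k+1$ and write $H=M_\varrho\diag(A,1)$, with $A$ positive hermitian, $\zeta\in\bC^k$ and $y'=A\zeta^*$. Then
\[
dH=(\det A)^2\,dA\,d\zeta\,d\varrho,\qquad\det H=\varrho\det A,\qquad{\rm tr}\,H={\rm tr}\,A+\varrho+\zeta A\zeta^*,
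\]
where in this proof $d\zeta$ is Lebesgue measure. Wick's formula gives
\[
\int P(\zeta,A\zeta^*)e^{-\zeta A\zeta^*}d\zeta=\pi^k(\det A)^{-1}{\bf E}(P)
\]
for every polynomial $P$. The remaining integral over $A$ is \eqref{eq:gind} for $(k,\lambda',\alpha+1)$. Dividing by its value gives the lemma.
\end{proof}

\begin{prop}\label{prop:fibre}
For large $\re t$, $v\in L_{\mu^\circ}$ and $v'\in L_\nu$, we have ${\mathcal G}(0,t)(v\otimes v')=G(t)\,[v',v]_{\nu,\mu^\circ}$, with $G(t)$ as in \eqref{eq:recI}.
\end{prop}

\begin{proof}
Write $y_\sigma=\sigma(y)$. On ${\mathcal F}$, Lemma \ref{lem:coord} gives $z_\sigma=\bi r_\sigma-\zeta_\sigma y_\sigma$ and $\zeta_\sigma=\sigma(\beta)-\bi r_\sigma\sigma(y^*)$. Hence
\[
dy\wedge dz\wedge d\zeta=\bi^d\,dy\wedge\bigwedge_\sigma dr_\sigma\wedge d\beta,\qquad\be(z)=\psi_n(-\beta y)\,e^{-2\pi r(1+y^*y)},\quad r=\sum_\sigma r_\sigma .
\]
For fixed $y$, the map $(\tau,a)\mapsto(r_\sigma)$ is an orientation preserving diffeomorphism onto $\bR_{>0}^\Sigma$.

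To change variables, insert a factor $e^{-\delta\|\beta\|^2}$ with $\delta>0$, which makes the integral absolutely convergent. In the old variables we may let $\delta\to0$ by Lemma \ref{lem:conv} (iv). In the new variables, the $y$-integral is the Fourier transform of a polynomial times a Gaussian. It is $O\bigl((1+\|\beta\|)^C(r+r^{-1})^Ce^{-\|\beta\|^2/(Cr)}\bigr)$ for some $C>0$, and this is integrable against $e^{-2\pi r}\prod r_\sigma^{\re t}$. So we may let $\delta\to0$ there too, and integrate over $y$, $\beta$ and $(r_\sigma)$ in this order.

Fix $(r_\sigma)$, and let $x\in\bK^k$. For a monomial $y^J$ in the entries of the $y_\sigma$, apply Fourier inversion at $x$ to the Schwartz function $y\mapsto y^J\exp(2\pi\sum_\sigma r_\sigma\sigma(y^*(x-y)))$. This gives
\[
\int\Bigl(\int y^J\,\be\bigl((\zeta_\sigma(x_\sigma-y_\sigma))_\sigma\bigr)\,dy\Bigr)d\beta=x^J.
\]
Differentiate in the entries of the $x_\sigma$ at $x=0$. The integral of $\zeta^Iy^J$ against $\be((-\zeta_\sigma y_\sigma)_\sigma)$ is then $\delta_{I,J}\,I!\,(2\pi\bi)^{-|I|}$. In other words, integration over $y$ and $\beta$ is the product over $\sigma$ of the forms ${\bf E}$ in the variables $\zeta_\sigma$ and $y'_\sigma=2\pi\bi\,y_\sigma$. So ${\mathcal G}(0,t)$ is a tensor product over $\sigma$. Omitting $\sigma$, the value of each factor at $v\otimes v'$ is
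\begin{equation}\label{eq:one}
\int_0^\infty e^{-2\pi r}r^t\,{\bf E}\bigl([u(0,y)^{-1}\gamma(\bi r-\zeta y,\zeta)v,\,v']_{\mu,\nu}\bigr)\,\bi\,dr .
\end{equation}

Put $\varrho=2\pi r$ and $z=\bi r-\zeta y$. Since $\epsilon\bi=2\pi\kappa$, we have $\bi\,dr=\epsilon\kappa\,d\varrho$ and
\[
M:=\begin{pmatrix}1_k&-\epsilon y\\\zeta&\epsilon z\end{pmatrix}=M_\varrho\diag(1_k,\kappa),\qquad\det M=\kappa\varrho .
\]
The matrix \eqref{eq:ug} has the same first $n-1$ columns as $\diag(M,1)\gamma(\epsilon,0)$. It is therefore obtained from the latter by right multiplication with a matrix which differs from $1_n$ only in the last column. Comparing determinants, the last diagonal entry of that matrix is $(\det M)^{-1}$. Hence
\[
u(0,y)^{-1}\gamma(z,\zeta)v=(\kappa\varrho)^{-\mu_n}\diag(M,1)\gamma(\epsilon,0)v .
\]

Let $\nabla\colon L_\mu\to L_\nu^*\otimes\det^j\cong L_\lambda$ be the $\GL_{n-1}$-map given by the pairing, where $\lambda_i=j-\nu_{n-i}$. Put $\tilde v=\nabla(\gamma(\epsilon,0)v)$. This vector lies in the $\GL_k$-constituent of highest weight $\mu^\circ$. So $\diag(1_k,\kappa)$ multiplies it by $\kappa^{|\lambda|-|\mu^\circ|}$, where $|\lambda|=\sum\lambda_i$. Thus \eqref{eq:one} is the value at $v'$ of
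\[
\epsilon\,(2\pi)^{-t}\,\kappa^{\,1-\mu_n+|\lambda|-|\mu^\circ|}\int_0^\infty e^{-\varrho}\varrho^{\,t-\mu_n}\,{\bf E}(M_\varrho\tilde v)\,d\varrho .
\]
By Lemma \ref{lem:gind}, the integral equals $\tilde v$ times $\prod_{l=1}^{n-1}\Gamma(t+e_{n,l})\big/\prod_{i=2}^{n-1}\Gamma(t+f_i)$. The exponent of $\kappa$ equals $\sum_le_{n,l}-\sum_if_i$. Finally $\tilde v(v')=[v',v]_{\nu,\mu^\circ}$ by \eqref{eq:rec}, which completes the proof.
\end{proof}

\end{document}
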